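\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathbf{g}}
\newcommand{\gt}{\widetilde{\mathbf{g}}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Mext}{\mathcal{M}_{\mathrm{ext}}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\tf}{\mathfrak{t}}
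\newcommand{\ab}{\underline{\alpha}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\pr}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\les}{\lesssim}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\begin{document}

\title{Nonlinear instability of extremal Kerr}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that extremal Kerr black holes are nonlinearly unstable solutions of the Einstein vacuum equations. We construct smooth asymptotically flat vacuum data which contain a trapped surface and converge, with all derivatives, to extremal Kerr data. In their developments, a fixed number of derivatives of the curvature become arbitrarily large, at points which can signal to arbitrarily distant observers. Thus the orbital stability recently established for $|a|<m$ fails for $|a|=m$, in every gauge and whatever the loss of derivatives. The main step is an existence theorem for analytic axisymmetric perturbations of extremal Kerr, on time scales which are polynomial in the inverse size of the data. It rests on a polynomial bound for the linearized equations in wave gauge, which we deduce from subextremal stability by a positivity argument.
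\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Kerr stability and the extremal case}

We first recall what is known for subextremal black holes, and formulate the question which remains at the endpoint of the Kerr family.

\subsubsection{Vacuum spacetimes and the Kerr family}

An initial data set for the Einstein vacuum equations $\Ric(\g)=0$ is a Riemannian $3$-manifold $(\Sigma,\gamma)$ together with a symmetric $2$-tensor $K$ satisfying the constraint equations. Each such data set has a maximal globally hyperbolic development. The Kerr metrics $\g_{a,m}$ are stationary axisymmetric solutions, and they describe black holes exactly when $\Delta=r^2-2mr+a^2$ has a real root, that is, when $|a|\le m$. In the \emph{subextremal} case $|a|<m$ the event horizon lies at a simple root of $\Delta$. In the \emph{extremal} case $|a|=m$ the root is double, and there is no redshift along the horizon.

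\subsubsection{The subextremal case}

The nonlinear stability of Kerr was proved for $|a|\ll m$ by Klainerman--Szeftel \cite{KS} and Giorgi--Klainerman--Szeftel \cite{GKS}. It has now been obtained for all $|a|<m$ by Hintz \cite{Hi}, and by Szeftel \cite{Sz} on the basis of the energy-Morawetz estimates of Ma--Szeftel \cite{MS1,MS2}. Apart from convergence to a final Kerr metric, such theorems assert orbital stability, which we record in a weak and rough form.

\begin{quote}
{\bf (OS)} For every integer $k$ and every $\eta>0$, data which are close enough to those of $\g_{a,m}$, in a norm with sufficiently many derivatives and weights, have a development whose exterior region stays $\eta$-close to $\g_{a,m}$ in $C^k$, in suitable coordinates regular at the future horizon.
\end{quote}

\subsubsection{The extremal case}

We ask whether (OS) holds for $|a|=m$. Every neighborhood of extremal Kerr contains horizonless Kerr metrics with $|a|>m$, so the question should be asked for perturbations which are still black holes, for instance those whose data contain a closed trapped surface. We show that the answer is negative even in this class.

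\subsection{State of the art on extremal black holes}

\subsubsection{Linear fields}

Aretakis proved decay for axisymmetric scalar waves outside extremal Kerr \cite{Ar1}. He also discovered conservation laws on degenerate horizons which force transversal derivatives to grow polynomially in time \cite{Ar2}. Lucietti--Reall \cite{LR} extended these conservation laws to the Teukolsky equation. Stronger growth occurs outside axisymmetry, see Casals--Gralla--Zimmerman \cite{CGZ} and Gajic \cite{Ga}. On the other hand, there are no growing modes by Teixeira da Costa \cite{TdC}, and axisymmetric linearized gravity has a positive conserved energy by Dain--Gentile de Austria \cite{DG}. For charged black holes, see Apetroaie \cite{Ap} and Fang--Giorgi--Wan \cite{FGW}.

\subsubsection{Nonlinear problems}

Semilinear wave equations on fixed extremal backgrounds are studied in \cite{Ar3,AAG}. For the Einstein--Maxwell--scalar field system in spherical symmetry, the Aretakis instability was observed numerically by Murata--Reall--Tanahashi \cite{MRT}. It was proved, along with a description of the dynamics near extremal Reissner--Nordstr\"om, by Angelopoulos--Kehle--Unger \cite{AKU1,AKU2}. These are the closest predecessors of our result. The conjectural picture in vacuum is discussed by Dafermos \cite{Da}. To our knowledge, no previous work controls vacuum perturbations of extremal Kerr for long enough to decide whether the instability survives the nonlinearity.

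\subsection{First version of the main result}

The precise forms of the next two theorems are Theorem \ref{thm:main} with Corollary \ref{cor:main}, and Theorem \ref{thm:life}.

\begin{theorem}[Main theorem, rough version]\label{thm:rough}
Orbital stability fails for extremal Kerr. More precisely, for every $N\ge1$ there is an integer $k$ with the following property. For all $a<m$ close to $m$ there is a smooth vacuum data set such that:
\begin{enumerate}
\item it contains a closed trapped surface;
\item it differs from the data of $\g_{a,m}$ by $O((m-a)^N)$, with all derivatives and with any prescribed polynomial rate of decay at infinity;
\item in its development, the $C^k$ norm of the curvature, measured in a parallel frame along a suitable ingoing light ray, tends to infinity as $a\to m$.
\end{enumerate}
Every point of this ray can send a signal to a radius which tends to infinity as $a\to m$.
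\end{theorem}

\begin{theorem}[Polynomial lifespan, rough version]\label{thm:roughlife}
There is $c>0$ such that every analytic axisymmetric perturbation of extremal Kerr data, of small size $\de$, has a development which stays close to Kerr and follows the linearized evolution up to times of order $\de^{-c}$, at distances $r-m\gtrsim\de^{c}$ from the horizon.
\end{theorem}

\begin{remark}[Relevance to the stability of subextremal Kerr]
The case $N=1$ shows that the assumption $|a|<m$ in the Kerr stability theorem cannot be removed. The general case shows that, for $k$ large, the size of the admissible perturbations in {\rm(OS)} must shrink faster than any prescribed power of $m-|a|$.
\end{remark}

\begin{remark}[Comparison with linear instability]
Linear growth alone only excludes a bound for the solution which is linear in the size of the data. For data of size $\de$, Cauchy stability justifies the linear approximation up to times of order $\log(1/\de)$. This suffices for an exponential instability, but a polynomial one has only reached the size $\de\log^k(1/\de)$ by then.
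\end{remark}

\begin{remark}[Scope of the result]
The integer $k$ is large and we do not compute it. We say nothing about times beyond $\de^{-c}$, and our result is compatible with stability in low norms, as proved in spherical symmetry in \cite{AKU1}. Axisymmetry and analyticity are essential to our proof of Theorem \ref{thm:roughlife}. However, by Cauchy stability, each data set in Theorem \ref{thm:rough} has an open neighborhood of smooth data without symmetry which contain a trapped surface and develop equally large curvature derivatives.
\end{remark}

\subsection{Strategy of the proof}

\subsubsection{Polynomial bounds on extremal Kerr}

The constants in the subextremal decay estimates are not controlled as $|a|\to m$, but a sign condition passes to the limit. Following Prabhu--Wald \cite{PW1}, we convert the linear stability of subextremal Kerr \cite{HHV} into the positivity of the canonical energy \cite{HW} of time derivatives of axisymmetric solutions. We never need this energy to be coercive. The Cauchy--Schwarz inequality already bounds the gauge invariant part of the Green operator in the sense of distributions. The gauge part is recovered by induction on the spin, using the fact that the stationary Killing field can be computed locally from the curvature. Ellipticity on axisymmetric tensors then gives Sobolev estimates, which lose a power of time and finitely many time derivatives.

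\subsubsection{The nonlinear problem}

As in the lower order estimate of \cite{MS1}, we regard the quasilinear terms as a source on exact Kerr. In \cite{MS1} the resulting loss of derivatives is repaired by a microlocal estimate on the perturbed metric. We have no such estimate. Instead, we use analytic data to perform a large but finite number of Picard iterations, in the spirit of optimal truncation in averaging theory \cite{Ne}. The error is then exponentially small, and Gr\"onwall's inequality is enough to remove it.

\subsubsection{The instability}

The conservation law of \cite{LR} and an $L^1$ estimate show that a time average of one linearized curvature component concentrates near the horizon. This statement involves only two derivatives of the curvature, so it passes to the nonlinear solution. Interpolation then forces the higher derivatives of the nonlinear curvature to be large. In particular, we do not need the linear approximation in the norm which grows.

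\subsection{Structure of the rest of the paper}

Section \ref{sec:prelim} fixes the setting. In Section \ref{sec:main} we state the main theorem and derive it from four intermediate results. These concern the Green operator, the lifespan, the linear instability and the initial data, and they are proved in Sections \ref{sec:green}, \ref{sec:life}, \ref{sec:aretakis} and \ref{sec:data} respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Normalized coordinates in Kerr}

By scaling we take $m=1$. We write $\g_a=\g_{a,1}$ for $a$ near $1$, and $\g=\g_1$ for extremal Kerr. In ingoing coordinates $(v,r,\theta,\phi)$, with $\zeta=r-ia\cos\theta$,
\[
|\zeta|^2\g_a^{-1}=\Delta\pr_r^2+2\big((r^2+a^2)\pr_v+a\pr_\phi\big)\pr_r+\pr_\theta^2+\Big(a\sin\theta\,\pr_v+\frac{\pr_\phi}{\sin\theta}\Big)^2 .
\]
The derivative $\pr_r$ is always taken at fixed $v$. Set
\[
\tau=v-r,\qquad y=r-1,\qquad x=r(\sin\theta\cos\phi,\sin\theta\sin\phi,\cos\theta),
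\]
and
\[
\MM=\{\tau\in\mathbb R,\ r\ge\tfrac12\},\qquad \Sigma=\MM\cap\{\tau=0\},\qquad \Mext=\{r>1\}.
\]
All norms of tensors refer to their components in the coordinates $(\tau,x)$. These components of $\g_a$ are analytic in $(a,x)$, uniformly on $\MM$, and differ from the Minkowski ones by $O(r^{-1})$. The slice $\Sigma$ is spacelike, and $(\gamma_a,K_a)$ denotes the data induced on it by $\g_a$. We write $T=\pr_v=\pr_\tau$, and call a tensor axisymmetric if it is annihilated by $\Lie_{\pr_\phi}$.

We recall a classical property of Kerr, see for instance \cite{FKK}. The self-dual Weyl tensor of $\g_a$, acting on self-dual $2$-forms, has a simple eigenvalue equal to a nonzero constant times $\zeta^{-3}$. Let $\mathcal J$ be the corresponding eigenform, normalized so that $\mathcal J_{\alpha\beta}\mathcal J^{\alpha\beta}$ is a suitable real constant. Then $\Re(\zeta\mathcal J)$ is a multiple of the principal conformal Killing--Yano form, and its divergence is $T$. A simple eigenvalue persists under perturbation. Hence every metric $\gt$ whose $2$-jet is near that of Kerr has covariantly defined fields $\zeta[\gt]$, $\mathcal J[\gt]$ and
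\begin{equation}\label{eq:natT}
T[\gt]:=\dv_{\gt}\Re\big(\zeta[\gt]\,\mathcal J[\gt]\big),\qquad T[\g_a]=T .
\end{equation}
The vectorfield $T[\gt]$ is a smooth function of the $3$-jet of $\gt$.

\subsection{Subregions of $\MM$}

On $(\Mext,\g)$, the Boyer--Lindquist time is $t=\tau+2y^{-1}-2\log y$. Its level sets are Cauchy hypersurfaces, and causal curves satisfy $|dr/dt|\le y^2/r^2$. For $L\ge2$ let
\[
\KK_L=\{|t|\le L,\ L^{-1}\le y\le L\},\qquad\text{so that}\qquad J^+(\KK_L)\cap J^-(\KK_L)\subset\KK_{3L}.
\]
The function $\tf=t+r/2$ is also a time function, with $\g^{-1}(d\tf,d\tf)\les-1$. The nonlinear solutions will be constructed on the lens-shaped regions
\[
\DD_L=\Mext\cap\{\tau\ge0,\ \tf\le L\}.
\]
Since $\tf-\tau$ grows like $2/y$ at the horizon and like $r/2$ at infinity, the set $\Mext\cap\{\tau\ge-1,\ \tf\le L\}$ is contained in $\KK_{CL}$ for a universal $C$.

In expressions such as $L^C$, the exponent may change from line to line. It depends only on the number of derivatives involved, and in particular not on the initial data.

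\subsection{Wave operators and the wave gauge}

We say that functions, $1$-forms and symmetric $2$-tensors have spin $s=0,1,2$. On a Kerr background define
\begin{gather*}
P_0=-\square,\qquad P_1=-\square,\qquad (P_2h)_{\alpha\beta}=-\square h_{\alpha\beta}-2R_{\alpha\mu\beta\nu}h^{\mu\nu},\\
D_1f=df,\qquad D_2\xi=\Lie_\xi\g_a,\qquad B_1\xi=\dv\xi,\qquad B_2h=\dv h-\tfrac12d\tr h .
\end{gather*}
Unless stated otherwise the background is $\g$. For $s=1,2$ we have the standard identities
\begin{equation}\label{eq:ids}
P_sD_s=D_sP_{s-1},\qquad B_sP_s=P_{s-1}B_s,\qquad B_sD_s=-P_{s-1}.
\end{equation}
The operator $P_s+D_sB_s$ is the Maxwell operator for $s=1$, and twice the linearized Ricci operator for $s=2$. We denote by $\langle\cdot,\cdot\rangle$ the spacetime integral of the metric contraction for $s=0,1$, and of $\frac12h\cdot h'-\frac14\tr h\tr h'$ for $s=2$. For these pairings, $P_s^\dagger=P_s$ and $D_s^\dagger=-B_s$.

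Let $G^s_\pm$ be the retarded and advanced Green operators of $P_s$ on the black hole exterior, see \cite{BGP}. They are adjoint to each other, they commute with $\Lie_T$ and $\Lie_{\pr_\phi}$, and by \eqref{eq:ids} they intertwine $D_s$ and $B_s$.

For $\gt=\g_a+h$, let $\Upsilon^\mu=\gt^{\alpha\beta}(\Gamma[\gt]-\Gamma[\g_a])^\mu_{\alpha\beta}$, and define the reduced Einstein operator
\begin{equation}\label{eq:reduced}
\RR_a(h):=2\Ric(\gt)-\Lie_\Upsilon\gt=:P_2h-\QQ(h).
\end{equation}
It is a quasilinear wave operator with principal part $-\gt^{\alpha\beta}\pr_\alpha\pr_\beta h$. Here $P_2$ refers to extremal Kerr. Thus $\QQ$ is the sum of a linear second order operator with coefficients $O(|1-a|)$, and of terms which are at least quadratic, rational in $h$ and polynomial in $\pr h,\pr^2h$. All coefficients are independent of $\tau$ and bounded with all their derivatives.

To a small perturbation $z=(q,\kappa)$ of $(\gamma_a,K_a)$ we attach Cauchy data $(h,\pr_\tau h)$ on $\Sigma$ in the usual way: $\gt$ induces $(\gamma_a,K_a)+z$, has the same lapse and shift as $\g_a$, and satisfies $\Upsilon=0$ on $\Sigma$. These Cauchy data are analytic functions of $(a,x,q,\pr q,\kappa)$ which vanish when $z=0$. If the constraints hold, then the solution of $\RR_a(h)=0$ has $\Upsilon=0$ and is vacuum.

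For any $z$, we denote by $h^z$ the solution of $P_2h^z=0$ whose Cauchy data are obtained by linearizing this prescription at $a=1$, $z=0$. It solves the linearized Einstein equations when $z$ solves the linearized constraints.

\subsection{Curvature along ingoing light rays}

On $\g_a$ consider
\[
e_3=-\pr_r,\qquad \eb=\frac1{\sqrt2\,\zeta}\Big(\pr_\theta-ia\sin\theta\,\pr_v-\frac{i}{\sin\theta}\pr_\phi\Big).
\]
The vectorfield $e_3$ is geodesic and generates the ingoing principal null direction. The complex vectorfield $\eb$ is null and orthogonal to $e_3$, and it is parallel along $e_3$ up to a phase and a multiple of $e_3$.

For a symmetric $2$-tensor $h$, let $\psi_a[h]$ be $(\zeta/|\zeta|)^4$ times the first variation of the Weyl scalar $\Psi_4=\Riem(e_3,\eb,e_3,\eb)$ in the direction $h$. Since $\Psi_3=\Psi_4=0$ in Kerr, this variation is unaffected by a first order change of the point or of the null frame. In particular it is gauge invariant. We write $\psi=\psi_1$.

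\begin{definition}[Ingoing rays]
Let $\gt=\g_a+h$ with $h$ small, let $I_\sigma=[1+\sigma,3]$ with $0<\sigma<1$, and let $p$ be a point with $r=3$ off the axis. At $p$, apply the linear isometry $(1+\g_a^{-1}h)^{-1/2}$ to $(e_3,\eb)$ to obtain vectors $(\tilde e_3,\tilde\eb)$. The \emph{ingoing ray} from $p$ is the affinely parametrized null geodesic $\beta:I_\sigma\to\MM$ of $\gt$ with $\beta(3)=p$ and $\beta'(3)=-\tilde e_3$. Extending $\tilde\eb$ by parallel transport, we set
\[
\ab_p:=\Riem[\gt](\beta',\tilde\eb,\beta',\tilde\eb):I_\sigma\to\mathbb C .
\]
\end{definition}

The derivatives of $\ab_p$ are components of the covariant derivatives of $\Riem[\gt]$ in a parallel frame. In Kerr, the parameter of $\beta$ is $r$ and $\ab_p=0$. Now apply Taylor's formula in $\vartheta\in[0,1]$ to the rays of $\g_a+\vartheta h$. They have bounded length, so we obtain, for $p=(v,3,\theta,\phi)$,
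\begin{equation}\label{eq:taylor}
\big\|\mu\,\ab_p-\psi_a[h](v,\cdot,\theta,\phi)\big\|_{C^2(I_\sigma)}\les\|h\|_{C^6}^2 .
\end{equation}
Here $\mu=\mu(a,r,\theta)$ is a smooth phase factor, and the norm of $h$ is taken on a neighborhood of the Kerr ray which contains all these rays.

\subsection{The Teukolsky equation and the Aretakis constant}

If $h$ is an axisymmetric solution of the linearized Einstein equations on extremal Kerr, then $\psi=\psi[h]$ solves the Teukolsky equation of spin $-2$ \cite{Te}. In ingoing coordinates \cite{TP} it reads
\begin{equation}\label{eq:teuk}
\OO\psi:=y^2\pr_r^2\psi+6y\,\pr_r\psi+\mathcal A\psi+\pr_v\Big(2(r^2+1)\pr_r\psi+(10r+4i\cos\theta)\psi+\sin^2\theta\,\pr_v\psi\Big)=0,
\end{equation}
where $\mathcal A=\frac1{\sin\theta}\pr_\theta\sin\theta\,\pr_\theta-4\cot^2\theta+2$. The operator $\mathcal A$ is self-adjoint on axisymmetric functions in $L^2(\mathbb S^2)$. Its eigenvalues $-(\ell-2)(\ell+3)$, $\ell\ge2$, are simple, and its kernel is spanned by $\sin^2\theta$. Set
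\[
\HH[\psi](v)=\int_{\mathbb S^2}\Big(4\pr_r\psi+(10+4i\cos\theta)\psi+\sin^2\theta\,\pr_v\psi\Big)\Big|_{r=1}\sin^2\theta .
\]
Then, whether or not $\psi$ solves \eqref{eq:teuk},
\begin{equation}\label{eq:cons}
\pr_v\HH[\psi]=\int_{\mathbb S^2}(\OO\psi)|_{r=1}\sin^2\theta .
\end{equation}
For solutions this is the conservation law of Lucietti--Reall \cite{LR}. We denote by $\HH(z)$ the value of $\HH[\psi[h^z]]$ at $\tau=0$. It depends only on the $3$-jet of $h^z$ on the sphere $\Sigma\cap\{r=1\}$, so it is a bounded linear functional of $z\in C^3\times C^2$.

\section{Statement and proof of the main theorem}\label{sec:main}

\subsection{Statement of the main theorem}

Throughout, $\ep>0$ is the size of the perturbation of $\g_a$, and
\begin{equation}\label{eq:constants}
\de=\max(|1-a|,\ep),\qquad L=\de^{-c},\qquad \sigma=L^{-1/3},
\end{equation}
where $c>0$ is a small universal constant. In purely linear statements, $L$ and $\sigma$ are free parameters.

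\begin{theorem}[Nonlinear instability, precise version]\label{thm:main}
There is $c>0$ such that, for every $\nu\ge7$, there are $\de_0>0$ and $\Lambda\ge1$ with the following property. Whenever $\de\le\de_0$, there is a smooth axisymmetric vacuum data set $(\gamma_a+q,K_a+\kappa)$ on $\Sigma$ such that:
\begin{enumerate}
\item For all multi-indices $\alpha$,
\begin{equation}\label{eq:decay}
|\pr^\alpha q|+r|\pr^\alpha\kappa|\les_{\alpha,\nu}\ep\,r^{-\nu-|\alpha|}.
\end{equation}
If $1-a\ge\Lambda\ep$, then the sphere $\Sigma\cap\{r=1\}$ is trapped.
\item The maximal development contains a region $(\DD_L,\gt)$ with $\|\gt-\g_a\|_{C^6(\DD_L)}\le\ep\de^{-1/10}$.
\item For every $k\ge3$, if $\de$ is small enough in terms of $k$ and $\nu$, there is an ingoing ray in $\DD_L$ along which
\begin{equation}\label{eq:growth}
\|\ab_p\|_{C^k(I_\sigma)}\gtrsim_{k,\nu}\ep\,\de^{-c(k-2)/21}.
\end{equation}
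Every point of this ray is joined to $\{r=L/4\}$ by a future timelike curve in $\DD_L$.
\end{enumerate}
\end{theorem}

The growth in \eqref{eq:growth} cannot be removed by a change of gauge.

\begin{corollary}[Failure of orbital stability]\label{cor:main}
Let $N\ge1$, $k>2+21N/c$, $a<1$ and $\ep=\Lambda^{-1}(1-a)^N$. There is $\eta>0$ such that, for all $a$ close enough to $1$, every time orientation preserving embedding $\Phi:\DD_L\to\MM$ satisfies
\[
\|\Phi_*\gt-\g\|_{C^{k+2}(\Phi(\DD_L))}\ge\eta .
\]
\end{corollary}

Kerr metrics with parameters near $(1,1)$ are close to $\g$ in $C^{k+2}(\MM)$, so the corollary also excludes closeness to any of them. Theorem \ref{thm:rough} follows from these two statements.

\subsection{Main intermediate results}

\begin{proposition}[Polynomial bounds for the Green operator]\label{prop:green}
For every sufficiently large integer $n$ there is an integer $p$ such that, for all $L\ge2$ and all smooth axisymmetric $f$ of spin $s\in\{0,1,2\}$ supported in $\KK_L$,
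\begin{equation}\label{eq:green}
\|G^s_\pm f\|_{H^{n+2}(\KK_L)}\les L^p\sum_{j\le p}\|\pr_\tau^jf\|_{H^n}.
\end{equation}
\end{proposition}

Here and below, $H^n$ denotes a spacetime Sobolev space. Let $\omega_0(\tau)$ be a cutoff which passes from $0$ to $1$ slightly before $\tau=0$. Then $\omega_0h^z=G^2_+([P_2,\omega_0]h^z)$ in $\Mext$, and by causality the source may be cut off in $\{\tf\ge2L\}$ without changing the solution on $\DD_L$. Hence there is a universal $p_0$ such that
\begin{equation}\label{eq:linpoly}
\|h^z\|_{C^6(\DD_L)}\les L^{p_0}\|z\|_{C^{p_0}(\Sigma)}\qquad\text{for all axisymmetric $z$ and all $L\ge2$}.
\end{equation}

\begin{theorem}[Polynomial lifespan, precise version]\label{thm:life}
There is a universal $c_0>0$ such that the following holds for $0<c\le c_0$, $A\ge1$, and $\de$ small enough in terms of $c$ and $A$. Let $(\gamma_a,K_a)+z$ be a smooth axisymmetric vacuum data set on $\Sigma$ with
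\begin{equation}\label{eq:analytic}
|\pr^\alpha z|\le\ep A^{|\alpha|+1}\alpha!\qquad\text{on }\{r\ge\tfrac34\},\text{ for all }\alpha.
\end{equation}
Then its maximal development contains $(\DD_L,\g_a+h)$, where $L=\de^{-c}$ and
\[
\|h\|_{C^6(\DD_L)}\le\ep\de^{-1/10},\qquad \|h-h^z\|_{C^6(\DD_L)}\le\ep\de^{1/3}.
\]
\end{theorem}

Fix a smooth function $\omega(\tau)$ equal to $0$ for $\tau\le2$ and to $1$ for $\tau\ge3$.

\begin{proposition}[Concentration at the horizon]\label{prop:conc}
Let $\dot z$ be an axisymmetric solution of the linearized constraints on extremal Kerr. Assume that all derivatives of $\dot z$ are $O(r^{-7})$ and that $\HH(\dot z)\ne0$. For small $\sigma>0$ there are functions $Y_\sigma(\theta)$, bounded in $L^2(\mathbb S^2)$, such that
\begin{equation}\label{eq:u}
u(r):=\int_{\mathbb R}\int_{\mathbb S^2}e^{-\sigma v}\,\omega\,\psi[h^{\dot z}]\,Y_\sigma\,dv
\end{equation}
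satisfies
\begin{equation}\label{eq:conc}
\NN:=\|u\|_{C^2(I_\sigma)}\gtrsim\sigma^{-1},\qquad \int_{I_\sigma}y^3|u|\,dr\les\sigma\NN .
\end{equation}
\end{proposition}

\begin{proposition}[Initial data]\label{prop:data}
Let $\nu\ge7$. There are $A\ge1$, a pair $\dot z$ as in Proposition \ref{prop:conc}, and, for all small $\de$, smooth axisymmetric vacuum data $(\gamma_a,K_a)+z$ which satisfy \eqref{eq:decay}, \eqref{eq:analytic} and
\begin{equation}\label{eq:zclose}
\|z-\ep\dot z\|_{C^n(\Sigma)}\les_n\ep\de^{1/2}\qquad\text{for all }n.
\end{equation}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}

We take the data of Proposition \ref{prop:data}, and fix $c\le\min(c_0,\frac1{10})$ with $cp_0\le\frac16$.

\step1 \emph{The trapped surface.} In Kerr, the spheres of constant $v$ and $r$ are also the Boyer--Lindquist spheres. Their area element is $\mathsf A^{1/2}\sin\theta\,d\theta\,d\phi$, where $\mathsf A=(r^2+a^2)^2-a^2\Delta\sin^2\theta$. Their expansion along a null normal $\ell$ is $\ell(r)\,\pr_r\log\mathsf A^{1/2}$, and $\pr_r\mathsf A>0$ at $r=1$.

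Normalize the two future null normals by $\ell_\pm(\tau)=1$. At $r=1$ and for $a$ near $1$, the ingoing one has $\ell_-(r)\les-1$. The product $\ell_+(r)\ell_-(r)$ is comparable to $-\g_a^{-1}(dr,dr)$, hence to $1-a$. Both expansions are therefore at most $-c_1(1-a)$ for some $c_1>0$. The perturbation changes them by $O(\ep)$, which gives (1) for $\Lambda$ large.

\step2 \emph{The development.} Theorem \ref{thm:life} gives (2), with $\gt=\g_a+h$. Together with \eqref{eq:linpoly} and \eqref{eq:zclose}, it also gives
\[
\|h-\ep h^{\dot z}\|_{C^6(\DD_L)}\les\ep\de^{1/3}.
\]
The Kerr rays with $3\le v\le\sigma^{-2}$ and $r\in I_\sigma$ satisfy $\tau\ge0$ and $\tf\les L^{2/3}$. The corresponding rays of $\gt$ deviate from them by $O(\de^{9/10})\ll\sigma$, so they lie in $\DD_L$. Since $\psi_a-\psi_1$ has coefficients $O(\de)$, we infer from \eqref{eq:taylor} that on all these rays
\begin{equation}\label{eq:close}
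\big\|\mu\,\ab_p-\ep\,\psi[h^{\dot z}]\big\|_{C^2(I_\sigma)}\les\ep\de^{1/3}.
\end{equation}

\step3 \emph{Averaging.} With $p=(v,3,\theta,\phi)$, set
\[
w(r)=\frac1\ep\int_3^{\sigma^{-2}}\int_{\mathbb S^2}e^{-\sigma v}\,\omega(v-r)\,\mu\,\ab_p(r)\,Y_\sigma\,dv .
\]
The integrand of \eqref{eq:u} vanishes for $v\le3$. By \eqref{eq:linpoly}, the range $v\ge\sigma^{-2}$ contributes $O(e^{-1/(2\sigma)})$ to $u$ in $C^2(I_\sigma)$. Thus \eqref{eq:close} yields $\|w-u\|_{C^2(I_\sigma)}\les\de^{1/3}\sigma^{-1}+e^{-1/(2\sigma)}\les1$. In view of \eqref{eq:conc},
\begin{equation}\label{eq:concw}
\|w\|_{C^2(I_\sigma)}\ge\tfrac12\NN,\qquad\int_{I_\sigma}y^3|w|\,dr\les\sigma\NN .
\end{equation}

\step4 \emph{Interpolation.} For $0<l\le1$ and $k\ge3$ we have
\begin{equation}\label{eq:interp}
\|w\|_{C^2(I_\sigma)}\les_k l^{-6}\int_{I_\sigma}y^3|w|\,dr+l^{k-2}\|w^{(k)}\|_{L^\infty(I_\sigma)}.
\end{equation}
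Indeed, on a subinterval of length $l$, the function $w$ differs from its Taylor polynomial of degree $k-1$ by $O(l^k\|w^{(k)}\|_{L^\infty})$. This polynomial is bounded by a constant times the average of its modulus over the right half of the subinterval, where $y\ge l/2$. Two derivatives cost a factor $l^{-2}$, both for the polynomial and for the remainder.

Take $l=\sigma^{1/7}$. By \eqref{eq:concw}, the first term on the right of \eqref{eq:interp} is $O(\sigma^{1/7}\NN)$ and can be absorbed. Therefore
\[
\sigma^{-1-(k-2)/7}\les\|w^{(k)}\|_{L^\infty(I_\sigma)}\les\frac1{\ep\sigma}\sup_p\|\ab_p\|_{C^k(I_\sigma)} .
\]
Since $\sigma=\de^{c/3}$, this is \eqref{eq:growth}.

\step5 \emph{Escape to large radii.} In ingoing coordinates, consider
\[
V=\frac32\Big(\pr_v+\frac{\pr_\phi}{r^2+1}\Big)+\frac{y^2}{2(r^2+1)}\pr_r,\qquad V(t)=1,\qquad \g(V,V)=-\frac{3y^2|\zeta|^2}{4(r^2+1)^2}.
\]
Its components are bounded and $|\gt-\g|\les\de^{9/10}\ll L^{-2}$, so $V$ is future timelike for $\gt$ on $\DD_L$. Its integral curve from a point of one of our rays reaches $r=L/4$ with $t\le L/2+O(L^{2/3})$, and hence within $\DD_L$. \qed

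\subsection{Proof of Corollary \ref{cor:main}}

Suppose that along a sequence $a\to1$ there are embeddings $\Phi$ with $\|\Phi_*\gt-\g\|_{C^{k+2}}\to0$. Let $\beta$ be the rays given by Theorem \ref{thm:main}, with initial points $p$. By the choice of $k$, we have $\|\ab_p\|_{C^k}\to\infty$.

The eigenvalues of the Weyl tensor of $\gt$ at $p$ equal those of $\Phi_*\gt$ at $\Phi(p)$. They determine $\zeta^3$ up to conjugation and up to $o(1)$. As $\Re\zeta>0$ and $|\Im\zeta|\le1$ on $\MM$, it follows that $r(\Phi(p))\to3$.

By covariance, $d\Phi$ maps $T[\gt]$ to $\pm T[\Phi_*\gt]$. By \eqref{eq:natT}, both fields are within $o(1)$ of $T$ at the points in question, and $T$ is uniformly timelike at $r=3$. Hence the linear isometries $d\Phi(p)$ are bounded. Any limit of them preserves the time orientation, the Weyl tensor and $dr=d\,\Re\zeta$. It therefore preserves $e_3$, which is the only future principal null vector with $e_3(r)=-1$.

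After time translations and passage to a subsequence, the initial points, velocities and frames of the geodesics $\Phi\circ\beta$ thus converge to those of an ingoing principal ray of $\g$. By Gr\"onwall's inequality, their velocities and parallel frames stay bounded on $I_\sigma$. The first $k$ covariant derivatives of $\Riem[\Phi_*\gt]$ are bounded as well. So $\|\ab_p\|_{C^k}$ is bounded, a contradiction. \qed

\section{Proof of Proposition \ref{prop:green}}\label{sec:green}

In this section all tensors are real and axisymmetric, and we omit the index $s$ when it is clear.

\subsection{A local gauge invariant}

For $s=1,2$ there is a differential operator $Z_s$ on $\g_a$, commuting with $\Lie_T$ and $\Lie_{\pr_\phi}$, such that
\[
Z_sD_s=\Lie_T .
\]
For $s=1$, take $Z_1\xi=\xi(T)$. For $s=2$, let $-Z_2h$ be the $1$-form dual to the first variation of the vectorfield \eqref{eq:natT} in the direction $h$. By covariance, this variation equals $\Lie_\xi T=-\Lie_T\xi$ when $h=\Lie_\xi\g_a$, as required. The coefficients of $Z_s$ are smooth in $(a,x)$. They grow at most polynomially in $r$, with all derivatives, since the gap between the eigenvalues of the Weyl tensor is of order $r^{-3}$.

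We set $\Pi_0=1$ and $\Pi_s=\Lie_T-D_sZ_s$ for $s=1,2$. Then
\begin{equation}\label{eq:Pi}
\Pi D=0,\qquad B\Pi^\dagger=0 .
\end{equation}
Thus $\Pi_2h$ is a local gauge invariant of the kind studied by Aksteiner--B\"ackdahl \cite{AB}.

\subsection{Positivity}

For the moment let $a<1$ and $s\in\{1,2\}$, and work in the exterior of $\g_a$. Write $G=G_+-G_-$. Let $\mathcal S$ be the space of all $h=GS$, where $S$ is compactly supported and $BS=0$. Such $h$ have spatially compact support and satisfy $Ph=0$ and $Bh=0$. They therefore solve the Maxwell or the linearized Einstein equations.

By Green's formula, the symplectic product of $GS$ with a solution $h'$ is a fixed multiple of $\langle S,h'\rangle$, see \cite{FH}. The canonical energy of \cite{HW} is thus the symmetric form
\begin{equation}\label{eq:canon}
\EE(h,h')=c_s\langle\Lie_TS,h'\rangle,\qquad h=GS,\quad h'\in\mathcal S,
\end{equation}
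where $c_s\ne0$ does not depend on $a$. It is invariant under time translations and under the Boyer--Lindquist reflection $\iota:(t,\phi)\mapsto(-t,-\phi)$. We use three known results for $a<1$.
\begin{itemize}
\item[(a)] For $s=1$, $\EE(h,h)\ge0$ for all $h\in\mathcal S$ (Prabhu--Wald \cite{PW2}).
\item[(b)] For $s=2$, $\EE(h,h)\ge0$ for all $h\in\mathcal S$ with $\iota^*h=-h$. This is the positivity of the kinetic energy (Prabhu--Wald \cite[Section 4]{PW1}).
\item[(c)] Consider a smooth solution of the linearized Einstein equations whose data, on an asymptotically flat slice crossing the future horizon, vanish for large $r$. It is the sum of a stationary linearized Kerr metric, a tensor $\Lie_V\g_a$, and a tensor which tends to zero as $\tau\to+\infty$, uniformly for bounded $r$ (H\"afner--Hintz--Vasy \cite{HHV}).
\end{itemize}

\begin{lemma}\label{lem:pos}
On extremal Kerr, for $s=0,1,2$, the symmetric bilinear form
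\[
\mathfrak b(f,f')=\langle f,\Lie_T^3\,\Pi\,G\,\Pi^\dagger f'\rangle
\]
is semidefinite on compactly supported axisymmetric tensors on $\Mext$.
\end{lemma}

\begin{proof}
For $s=0$, $\mathfrak b(f,f)$ is a fixed multiple of the $T$-energy of $TGf$. This energy is nonnegative, because the shift of the $t$-foliation is proportional to $\pr_\phi$.

Let $s\ge1$. For fixed $f$, the number $\mathfrak b(f,f)$ only involves the metric on a compact subset of $\Mext$, and it is continuous as $a\to1$. For $a<1$, set $h=G\Pi^\dagger f$. This belongs to $\mathcal S$ by \eqref{eq:Pi}, and $\EE(\Lie_Th,\Lie_Th)=c_s\mathfrak b(f,f)$. It therefore suffices to show that
\begin{equation}\label{eq:posT}
\EE(\Lie_Th,\Lie_Th)\ge0\qquad\text{for }a<1,\ h\in\mathcal S .
\end{equation}
For $s=1$ this is (a). For $s=2$, the even and odd subspaces for $\iota$ are $\EE$-orthogonal, so we may assume $\iota^*h=\pm h$. If $h$ is even, then $\Lie_Th$ is odd and (b) applies.

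For odd $h$ we give a direct version of the instability argument of \cite{PW1}. Let $h_t$ be the time translate of $h$ by $t$, and set $E(t)=\EE(h,h_t)$. Then $E$ is even, $\EE(h_t,h_{t'})=E(t-t')$, and $E''(0)=-\EE(\Lie_Th,\Lie_Th)$.

The function $E$ is bounded. Indeed, for large $t$ we may replace $h_t$ in \eqref{eq:canon} by the translate of $G_+S$. This tensor extends smoothly across the future horizon, and (c) applies to it. The pure gauge part does not contribute, since $B\Lie_TS=0$.

Now $\frac12(h_t+h_{-t})$ is odd. By (b) and the Cauchy--Schwarz inequality,
\[
E(t)^2\le\tfrac12E(0)\big(E(0)+E(2t)\big).
\]
Suppose that $E''(0)>0$. Then $E$ is not identically zero, so $E(0)>0$, and $E(t_0)=E(0)\cosh b$ for some $t_0,b>0$. The last inequality gives $E(2^jt_0)\ge E(0)\cosh(2^jb)$ for all $j$, which is impossible. Hence \eqref{eq:posT} holds.
\end{proof}

\subsection{Tempered operators}

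From now on the background is extremal Kerr.

\begin{definition}
A linear map $X$ from compactly supported smooth axisymmetric tensors on $\Mext$ to smooth ones is \emph{tempered} if, for some $p$,
\[
|\langle f',Xf\rangle|\les L^p\|f\|_{H^p}\|f'\|_{H^p}\qquad\text{for all $L\ge2$ and all $f,f'$ supported in $\KK_L$}.
\]
It is \emph{retarded} if $\supp Xf\subset J^+(\supp f)$ for all $f$.
\end{definition}

Tempered operators are preserved by taking adjoints, and by composition with $D$, $B$, $\Pi$, $\Pi^\dagger$ and $\Lie_T$.

\begin{lemma}\label{lem:temp}
The following statements hold, as do their time reversals.
\begin{enumerate}
\item If $X$ is retarded and $\Lie_TX$ is tempered, then $X$ is tempered.
\item If $G^s_+$ is tempered, then \eqref{eq:green} holds for $G^s_\pm$.
\item If $G^s_+$ is tempered and $X$ is retarded and tempered, then $G^s_+X$ is retarded and tempered.
\end{enumerate}
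\end{lemma}

\begin{proof}
(1) Let $f''=-\chi(t)\int_t^\infty f'$, where the integral is along the orbits of $T$, $\chi=1$ for $t\ge-L-1$ and $\chi=0$ for $t\le-L-2$. Then $\Lie_Tf''=f'$ on the support of $Xf$. Hence $\langle f',Xf\rangle=-\langle f'',\Lie_TXf\rangle$.

(2) By duality $G_-$ is tempered too. Let $U=G_\pm f$. As test tensors can be averaged in $\phi$, and $G_\pm$ commutes with $\pr_\tau$, for any fixed $C'$ we have
\begin{equation}\label{eq:weak}
\|\pr_\tau^jU\|_{H^{-p}(\KK_{C'L})}\les L^p\|\pr_\tau^jf\|_{H^p}.
\end{equation}
In Boyer--Lindquist coordinates,
\[
|\zeta|^2\g^{-1}(\xi,\xi)=-\frac{\big((r^2+1)\xi_t+\xi_\phi\big)^2}{y^2}+y^2\xi_r^2+\xi_\theta^2+\Big(\sin\theta\,\xi_t+\frac{\xi_\phi}{\sin\theta}\Big)^2 .
\]
Hence, for $C$ large, the operator $P-L^C(\Lie_T^2+\Lie_{\pr_\phi}^2)$ is elliptic in all four variables on $\KK_{2L}$. Its coefficients, their derivatives and the inverse of its ellipticity constant are bounded by powers of $L$. We apply interior elliptic estimates on balls whose radius is a negative power of $L$. Since $\Lie_{\pr_\phi}U=0$, we get for every $l\in\mathbb Z$
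\[
\|U\|_{H^{l+2}(\KK_L)}\les L^{C}\Big(\|f\|_{H^l}+\|\pr_\tau^2U\|_{H^l(\KK_{2L})}+\|U\|_{H^l(\KK_{2L})}\Big).
\]
The same holds for the time derivatives of $U$. For $n\ge p$, we iterate from $l=n$ until $l\le-p$ and conclude with \eqref{eq:weak}.

(3) Let $\chi$ be an axisymmetric cutoff equal to $1$ on $\KK_{3L}$, supported in $\KK_{4L}$, and with derivatives bounded by powers of $L$. Then $\langle f',G_+Xf\rangle=\langle\chi G_-f',Xf\rangle$, and we apply (2) to $G_-f'$.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:green}}

By Lemma \ref{lem:temp}, it suffices to show that $G^s_+$ is tempered for $s=0,1,2$.

\step1 \emph{The operator $\Pi G_+\Pi^\dagger$ is tempered.} Set $X=\Lie_T^3\Pi G_+\Pi^\dagger$. On $\KK_{3L}$, in the coordinates $(t,x)$, the metric, its inverse, the lapse, the inverse lapse and their derivatives are bounded by powers of $L$. Consequently, for a suitable $l=L^{-C}$, the standard energy estimates on $t$-intervals of length $10\,l$ have constants $O(L^C)$.

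Use a partition of unity in $t$ to write $f=\sum f_i$ and $f'=\sum f'_j$, with $O(L^C)$ pieces supported in $t$-intervals of length $l$. The energy estimates give, for some $p$,
\[
|\mathfrak b(f_i,f_i)|\les L^C\|f\|_{H^p}^2,\qquad |\mathfrak b(f'_j,f'_j)|\les L^C\|f'\|_{H^p}^2 .
\]
They also bound $\langle f'_j,Xf_i\rangle$ by $L^C\|f\|_{H^p}\|f'\|_{H^p}$ when the two intervals meet. If the interval of $f'_j$ lies before that of $f_i$, this pairing vanishes. If it lies after, then by Lemma \ref{lem:pos}
\[
|\langle f'_j,Xf_i\rangle|=|\mathfrak b(f'_j,f_i)|\le|\mathfrak b(f'_j,f'_j)|^{1/2}|\mathfrak b(f_i,f_i)|^{1/2},
\]
however large the time separation is. Summing over $i,j$ shows that $X$ is tempered. By Lemma \ref{lem:temp}(1), so is $\Pi G_+\Pi^\dagger$, and therefore also its adjoint $\Pi G_-\Pi^\dagger$. This settles the case $s=0$.

\step2 \emph{Induction on the spin.} Let $s\ge1$, and assume that $G'_+:=G_+^{s-1}$ is tempered. For $U=G_+f$ we have $\Lie_TU=\Pi U+DZU$ and $BU=G'_+Bf$. Applying $B$ to the first relation and using \eqref{eq:ids}, we find $P_{s-1}ZU=B\Pi U-\Lie_TBU$. All these tensors are supported in $J^+(\supp f)$, so $ZU=G'_+(B\Pi U-\Lie_TBU)$. In other words,
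\begin{equation}\label{eq:star}
\Lie_TG_+=(1+DG'_+B)\,\Pi G_+-\Lie_TD\,G'_+G'_+B .
\end{equation}
Compose \eqref{eq:star} on the right with $\Pi^\dagger$. The last term drops out by \eqref{eq:Pi}, so Step 1 and Lemma \ref{lem:temp} show that $G_+\Pi^\dagger$ is tempered. The time reversed argument shows that $G_-\Pi^\dagger$ is tempered, and hence so is its adjoint $\Pi G_+$. Using \eqref{eq:star} and Lemma \ref{lem:temp} once more, we conclude that $G_+$ is tempered. \qed

\section{Proof of Theorem \ref{thm:life}}\label{sec:life}

Fix $n\ge12$ and $p$ such that \eqref{eq:green} holds for $s=2$. Implicit constants may depend on $A$, but all exponents are universal. All cutoff functions are taken in the Gevrey class $2$, so that their $j$-th derivatives are $O(C^j(j!)^2)$.

\step1 \emph{Reduction to a forward problem.} By \eqref{eq:analytic} and the Cauchy--Kovalevskaya theorem, the equation $\RR_a(h^0)=0$, with the Cauchy data attached to $z$, has an axisymmetric solution on a slab $\{|\tau|\le\tau_0,\ r\ge\frac78\}$ with $\tau_0=\tau_0(A)\le1$. It is holomorphic and $O(\ep)$ on a complex neighborhood of the slab of fixed width. The factor $\ep$ follows from the Schwarz lemma, applied after multiplying the Cauchy data by a complex parameter. Local energy estimates give, after decreasing $\tau_0$,
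\begin{equation}\label{eq:slab}
|\pr^\alpha(h^0-h^z)|\les_\alpha\ep\de\qquad\text{on }\{|\tau|\le\tau_0,\ r\ge1\}.
\end{equation}

Let $\omega_0=0$ for $\tau\le-\tau_0/2$ and $\omega_0=1$ for $\tau\ge-\tau_0/4$. Set $F=\RR_a(\omega_0h^0)$ on the slab, and $F=0$ elsewhere. We shall solve
\begin{equation}\label{eq:forward}
\RR_a(h)=F\quad\text{on }\Mext\cap\{\tf\le L\},\qquad h=0\quad\text{for }\tau\le-\tau_0/2 .
\end{equation}
By uniqueness, the solution agrees with $h^0$ near $\Sigma$. It therefore defines a vacuum development of the data on $\DD_L$.

\step2 \emph{Norms.} For a small constant $b=b(A)>0$ and $f$ compactly supported in $\Mext$, let
\[
\|f\|_{n,N}=\sum_{j=0}^N\frac{b^j}{(j!)^2}\|\pr_\tau^jf\|_{H^n}.
\]
By Leibniz' rule, this is an algebra norm with a constant independent of $N$. Moreover,
\[
\|\pr_\tau^jf\|_{n,N-p}\les N^{2p}\|f\|_{n,N}\qquad\text{for }j\le p\le N .
\]
The structure of $\QQ$ described after \eqref{eq:reduced} gives, for $h,h'$ small in $\|\cdot\|_{n+2,N}$,
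\begin{equation}\label{eq:Q}
\|\QQ(h)-\QQ(h')\|_{n,N}\les\big(\de+\|h\|_{n+2,N}+\|h'\|_{n+2,N}\big)\|h-h'\|_{n+2,N}.
\end{equation}
Let $\chi=\chi_0(\tf/L)$, where $\chi_0=1$ on $(-\infty,2]$ and $\chi_0=0$ on $[3,\infty)$. If $b$ is small, multiplication by $\chi$ has norm $O(L^C)$ on tensors supported in $\{\tau\ge-1\}$, and $\|\chi F\|_{n,N}\les\ep L^C$, both uniformly in $N$. Since $G_+$ commutes with $\pr_\tau$, \eqref{eq:green} yields
\begin{equation}\label{eq:G}
\|\chi G_+f\|_{n+2,N-p}\les L^CN^{2p}\|f\|_{n,N}
\end{equation}
for all axisymmetric $f$ supported in $\Mext\cap\{\tau\ge-1,\ \tf\le3L\}$.

\step3 \emph{Iteration.} Let $J=\lceil L^{C_*}\rceil$, where the universal constant $C_*$ is chosen in Step 4. Define
\[
h_0=0,\qquad h_{j+1}=\chi\,G_+\big(\chi F+\QQ(h_j)\big),\qquad 0\le j\le J .
\]
These tensors are smooth, axisymmetric, and supported in $\{\tau\ge-\tau_0/2,\ \tf\le3L\}$. Put $d_j=\|h_{j+1}-h_j\|_{n+2,\,p(J-j)}$, and note that the norms increase with $N$. By \eqref{eq:Q} and \eqref{eq:G}, there is $\Theta\les L^{C'}$, with $C'$ depending only on $C_*$, such that
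\[
d_0\le\ep\Theta,\qquad d_j\le\Theta\Big(\de+\sum_{i<j}d_i\Big)d_{j-1}\quad(1\le j\le J),
\]
as long as the sum is small. Choose $c_0$ so small that $\Theta\le\de^{-1/20}$ for small $\de$. Since $\ep\le\de$, induction gives $d_j\le\ep\Theta\de^{j/2}$. Hence
\begin{equation}\label{eq:iter}
\|h_J\|_{H^{n+2}}\le2\ep\Theta,\qquad \|h_J-h_1\|_{H^{n+2}}\le2\ep\Theta\de^{1/2}.
\end{equation}
On $\{\tf\le2L\}$ we have $\RR_a(h_J)-F=P_2(h_J-h_{J+1})$, so that
\begin{equation}\label{eq:error}
\|\RR_a(h_J)-F\|_{H^n(\{\tf\le2L\})}\les\ep e^{-J}.
\end{equation}

\step4 \emph{Removal of the error.} We look for a solution of \eqref{eq:forward} in the form $h=h_J+w$. Then $w$ solves a quasilinear wave equation whose source is bounded by \eqref{eq:error}, and $w=0$ for $\tau\le-\tau_0/2$. In particular, $w$ has compact support on each level set of $\tf$.

In the coordinates $(\tf,x)$, on $\{\tau\ge-1,\ \tf\le2L\}$, the coefficients of $\g$ and the hyperbolicity constants of the foliation are bounded by powers of $L$. This remains true for perturbations of $\g$ of size $L^{-C_1}$, with $C_1$ universal. Let $\mathsf E(\tf)$ be the sum of the $L^2$ norms of $\pr^\alpha w$, $|\alpha|\le8$, on a level set of $\tf$. As long as $\de+\|h_J\|_{H^{n+2}}+\mathsf E\le L^{-C_1}$, the standard energy estimate and Gr\"onwall's inequality give
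\[
\mathsf E(\tf)\les\exp(L^{C_2})\,\ep e^{-J},
\]
where $C_2$ is universal and does not depend on $J$.

We take $C_*=C_2+1$, and decrease $c_0$ so that $\de^{1/2}\le L^{-C_1}$. The continuity argument then closes. Thus $w$ exists on $\{\tf\le L\}$, it is smooth by persistence of regularity, and $\|w\|_{C^6(\DD_L)}\les\ep e^{-J/2}$.

\step5 \emph{Comparison with the linear solution.} By \eqref{eq:slab}, $F-P_2(\omega_0h^z)$ is $O(\ep\de)$ with all derivatives. On $\DD_L$ we have $h_1=G_+F$ and $h^z=G_+P_2(\omega_0h^z)$, so \eqref{eq:green} gives $\|h_1-h^z\|_{C^6(\DD_L)}\les\ep\de L^C$. Together with \eqref{eq:iter} and Step 4, this proves both estimates of the theorem when $c_0$ is small. \qed

\section{Proof of Proposition \ref{prop:conc}}\label{sec:aretakis}

Write $\psi=\psi[h^{\dot z}]$.

\step1 \emph{Separation of variables.} The operator $\mathcal A_\sigma=\mathcal A+4i\sigma\cos\theta+\sigma^2\sin^2\theta$ is a bounded perturbation of $\mathcal A$, and it is symmetric for the bilinear pairing on $\mathbb S^2$. Since $0$ is a simple eigenvalue of $\mathcal A$, for small $\sigma$ there are $\lambda_\sigma=O(\sigma)$ and $Y_\sigma=\sin^2\theta+O_{L^2}(\sigma)$ with $\mathcal A_\sigma Y_\sigma=\lambda_\sigma Y_\sigma$.

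By \eqref{eq:linpoly}, the derivatives of $\psi$ of order at most $4$ are bounded by a power of $\tau+y+y^{-1}$ on $\Mext\cap\{\tau\ge0\}$. As $v=\tau+r$, the integral \eqref{eq:u} converges for all $r>1$, and $u,u'$ decay exponentially as $r\to\infty$. By \eqref{eq:teuk},
\begin{equation}\label{eq:ode}
y^2u''+\big(6y+2\sigma(r^2+1)\big)u'+(10\sigma r+\lambda_\sigma)u=f,\qquad f:=\int_{\mathbb R}\int_{\mathbb S^2}e^{-\sigma v}\,\OO(\omega\psi)\,Y_\sigma\,dv .
\end{equation}
The function $\OO(\omega\psi)=[\OO,\omega]\psi$ is supported in $\{2\le\tau\le3\}$. There $\psi$ is smooth up to $r=1$, and its derivatives are $O(r^{-7})$ by finite speed of propagation. So $|f|\les r^{-5}$, uniformly in $\sigma$. Moreover, by \eqref{eq:cons},
\[
f(1+\sigma)=\int_{\mathbb R}\pr_v\HH[\omega\psi]\,dv+O(\sigma)=\HH(\dot z)+O(\sigma).
\]

\step2 \emph{The lower bound.} At $y=\sigma$, all the coefficients on the left of \eqref{eq:ode} are $O(\sigma)$. Since $\HH(\dot z)\ne0$, we obtain $\sigma\NN\gtrsim1$.

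\step3 \emph{The $L^1$ bound.} The first two coefficients in \eqref{eq:ode} are real. Kato's inequality therefore gives, in the sense of distributions,
\[
y^2|u|''+\big(6y+2\sigma(r^2+1)\big)|u|'+(10\sigma r+\Re\lambda_\sigma)|u|\ge-|f| .
\]
Using $r^2+1=y^2+2y+2$, we compute the adjoint operator on $y^3$:
\[
(y^5)''-\Big(\big(6y+2\sigma(r^2+1)\big)y^3\Big)'+(10\sigma r+\Re\lambda_\sigma)y^3=-(4+6\sigma-\Re\lambda_\sigma)y^3-12\sigma y^2\le-3y^3 .
\]
Multiply the inequality for $|u|$ by $y^3$ and integrate over $y\ge\sigma$. There is no contribution from infinity, and the boundary terms at $y=\sigma$ are $O(\sigma^4\NN)$. Hence
\[
3\int_{1+\sigma}^\infty y^3|u|\,dr\le\int_1^\infty y^3|f|\,dr+O(\sigma^4\NN)\les1+\sigma^4\NN\les\sigma\NN,
\]
where the last inequality uses Step 2. \qed

\section{Proof of Proposition \ref{prop:data}}\label{sec:data}

We follow the elliptic method of Corvino--Schoen \cite{CS}. Since no condition is imposed on the data at the inner boundary of $\Sigma$, there is no obstruction to fast decay. Increasing $\nu$, we may assume that it is not an integer.

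Let $C^{l,1/2}_{\nu}$ be the weighted H\"older space of axisymmetric tensors on $\Sigma$ which decay like $r^{-\nu}$, each derivative gaining a factor $r^{-1}$. Set
\[
\mathcal X=C^{3,1/2}_\nu\times C^{2,1/2}_{\nu+1},\qquad \mathcal Y=C^{1,1/2}_{\nu+2}.
\]
For $(\gamma,K)=(\gamma_a,K_a)+z$, let
\[
\CC_a(z)=\big(R_\gamma-|K|^2+(\tr K)^2,\ \dv K-d\tr K\big).
\]
This is a smooth map from a neighborhood of $(1,0)$ in $\mathbb R\times\mathcal X$ to $\mathcal Y$, with $\CC_a(0)=0$. We denote by $\CC'$ its derivative in $z$ at $(1,0)$.

\step1 \emph{A right inverse of $\CC'$.} For a function $\varphi$ and a vectorfield $W$ in $C^{3,1/2}_\nu$ which vanish on $\pr\Sigma$, set
\[
\mathcal W(\varphi,W)=\Big(\varphi\gamma_1,\ \Lie_W\gamma_1-\tfrac12(\dv W)\gamma_1\Big)\in\mathcal X .
\]
Then $\CC'\mathcal W$ equals $\operatorname{diag}(-2\Delta_{\gamma_1},\Delta_{\gamma_1})$ up to terms $O(r^{-2})\pr+O(r^{-3})$. By the theory of elliptic systems in weighted spaces \cite{Ba,MP}, it is Fredholm. Its range is the annihilator of a finite dimensional space $\Xi$ of smooth axisymmetric fields of polynomial growth.

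Let $\mathcal P\subset\mathcal X$ be the space of axisymmetric pairs whose components are polynomials times $e^{-|x|^2}$. It is dense among axisymmetric Schwartz pairs. Suppose that $\xi\in\Xi$ annihilates $\CC'\mathcal P$. Then its extension by zero to $\{r>\frac14\}$ solves $(\CC')^*\xi=0$ in the sense of distributions. This is the equation for Killing initial data, whose solutions are smooth and determined by a finite jet at one point. Hence $\xi=0$.

It follows that there is a finite dimensional subspace $\mathcal P_0\subset\mathcal P$ such that
\[
(\varphi,W,z_0)\longmapsto\CC'\big(\mathcal W(\varphi,W)+z_0\big),\qquad z_0\in\mathcal P_0,
\]
is a surjective Fredholm map onto $\mathcal Y$. Choosing a bounded right inverse of this map, we obtain a bounded operator $\mathcal I:\mathcal Y\to\mathcal X$ with $\CC'\mathcal I=1$, whose values have the form $\mathcal W(\varphi,W)+z_0$.

\step2 \emph{A linear solution with nonzero Aretakis constant.} Let $e^1,e^2$ be the $1$-forms which are $\g$-dual to the unit vectors in the directions $\pr_\theta,\pr_\phi$. Let $\chi(r)$ be a compactly supported cutoff equal to $1$ near $r=1$. For large $\lambda$, set
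\[
h_\lambda=e^{i\lambda y}\chi(r)\sin^2\theta\,(e^1\otimes e^1-e^2\otimes e^2).
\]
This complex tensor is smooth, also on the axis. It is trace free and annihilates $\nabla r$ and $\nabla\tau$. Consequently
\[
B_2h_\lambda=O(1),\qquad P_2h_\lambda=\lambda^2y^2|\zeta|^{-2}h_\lambda+O(\lambda),
\]
where each derivative of the remainders costs a factor $\lambda$.

Let $z_\lambda$ be the linearized data induced by $h_\lambda$. The leading term of $P_2h_\lambda$ is trace free and annihilates the normal of $\Sigma$, so it does not contribute to the constraints. Hence $\|\CC'z_\lambda\|_{\mathcal Y}\les\lambda^{5/2}$.

Next, $h_\lambda$ does not perturb the lapse and shift. So $h^{z_\lambda}-h_\lambda$ vanishes on $\Sigma$, and its $\tau$-derivative there is $O(1)$. Since $y^2$ vanishes to second order at $r=1$, the wave equation shows that the $3$-jet of this difference on $\Sigma\cap\{r=1\}$ is $O(\lambda^2)$.

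Finally, $e_3(r)=-1$ and $\eb(r)=0$, so that $\psi[h_\lambda]=\frac12\lambda^2(\zeta/|\zeta|)^4h_\lambda(\eb,\eb)+O(\lambda)$, up to the sign convention for the curvature. On the horizon, $h_\lambda(\eb,\eb)=\sin^2\theta\,|\zeta|^2\zeta^{-2}$. Therefore
\[
\HH(z_\lambda)=\pm2i\lambda^3\int_{\mathbb S^2}\sin^4\theta\,\frac{1-i\cos\theta}{1+i\cos\theta}+O(\lambda^2).
\]
The real part of the integrand is $\sin^6\theta/(1+\cos^2\theta)$, so the integral is not zero. Since $\HH$ is bounded on $\mathcal X$, we get $\HH(z_\lambda-\mathcal I\CC'z_\lambda)\ne0$ for large $\lambda$.

Taking the real or the imaginary part of $z_\lambda$ and approximating it, we find a real $z_*\in\mathcal P$ such that
\[
\dot z:=z_*-\mathcal I\CC'z_*\qquad\text{satisfies}\qquad\CC'\dot z=0,\quad\HH(\dot z)\ne0 .
\]

\step3 \emph{The nonlinear constraints.} By the implicit function theorem, the equation $\CC_a(\ep z_*+\mathcal If)=0$ has a unique small solution $f=f(a,\ep)\in\mathcal Y$. It is smooth in $(a,\ep)$ and vanishes for $\ep=0$. Setting $z=\ep z_*+\mathcal If$, we obtain
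\[
\|z\|_{\mathcal X}\les\ep,\qquad\|z-\ep\dot z\|_{\mathcal X}\les\ep\de .
\]
Write $z=\mathcal W(\varphi,W)+z_1$, where $z_1=O(\ep)$ lies in a fixed finite dimensional subspace of $\mathcal P$. Then $\CC_a(z)=0$ is a second order elliptic system for $(\varphi,W)$, which is $O(\ep)$ in $C^{3,1/2}_\nu$. Scaled Schauder estimates give \eqref{eq:decay}, and the corresponding bounds for $\dot z$. Interpolation then gives \eqref{eq:zclose}.

On balls of radius $\frac18$ centered in $\{r\ge\frac34\}$, this system is analytic, uniformly in the center and in $(a,\ep)$. Morrey's estimates \cite{Mo} give uniform analytic bounds for $(\varphi,W)$. We may therefore regard the system as a linear one, with uniformly analytic coefficients and with a source which is $O(\ep)$ in an analytic norm. The interior estimates of Morrey--Nirenberg \cite{MN} then yield \eqref{eq:analytic}. \qed

\end{document}
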